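# Global in time convergence of domain walls and vortex strings to minimal surfaces in Minkowski space time

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We prove that thin domain walls and vortex strings in relativistic field theory move like timelike minimal surfaces for all times, with an error that does not grow. A domain wall of thickness $\varepsilon$ is a real solution of
$$
-\partial_t^2\Phi+\Delta\Phi=\varepsilon^{-2}W'(\Phi)\qquad\text{on }\mathbf R^{1+(n+1)},\quad n\ge1. \tag{1.1}
$$
Here $W\ge 0$ is smooth, $W(\pm1)=0$, $W''(\pm1)>0$ and $W>0$ on $(-1,1)$. A vortex string is a solution of the self-dual abelian Higgs model
$$
D^aD_a\Phi=-\frac{1-|\Phi|^2}{2\varepsilon^2}\,\Phi,\qquad \varepsilon^2\partial^bF_{ab}=\operatorname{Im}(\bar\Phi D_a\Phi)\qquad\text{on }\mathbf R^{1+3}, \tag{1.2}
$$
where $\Phi$ is complex, $D=\partial-iA$ and $F=dA$. We write points as $(t,x,z)$ with $x\in\mathbf R^n$ and $z\in\mathbf R^k$. Thus $k=1$ for (1.1), while $n=1$ and $k=2$ for (1.2).

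Let $\Sigma=\{z=\phi(t,x),\ t\ge0\}$ be a smooth timelike graph with vanishing mean curvature. For $k=1$ this means
$$
\partial^\alpha\Big(\frac{\partial_\alpha\phi}{\sqrt{1+|\nabla_x\phi|^2-\phi_t^2}}\Big)=0. \tag{1.3}
$$
If $n=1$ we assume only that the initial data of $\phi$ have compact support. If $n\ge2$ we assume that, with $r=1+t+|x|$,
$$
\sum_{|I|\le3}|\Gamma^I\phi|\le C_0\,r^{-(n-1)/2},\qquad 1+|\nabla_x\phi|^2-\phi_t^2\ge 1/C_0. \tag{1.4}
$$
Here $\Gamma$ runs over the translations, rotations, boosts and the scaling of $\mathbf R^{1+n}$. Lindblad [L1, (2.19)] proved that all small data in $C_0^\infty$ give a global solution of (1.3) satisfying (1.4). We do not need $\phi$ to be small.

Let $\nu_1,\dots,\nu_k$ be the orthonormal normals of $\Sigma$, extended to be independent of $z$, and write $\nu=\nu_1$ if $k=1$. The failure of the field to look like a flat defect tangent to $\Sigma$ is measured by
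$$
E=\varepsilon\big|\partial\Phi-\varepsilon^{-1}\sqrt{2W(\Phi)}\,\nu\big|^2 \tag{1.5}
$$
for walls, and by
$$
E=|D^\top\Phi|^2+|D_{\nu_1}\Phi+iD_{\nu_2}\Phi|^2+\Big|\varepsilon F-\frac{1-|\Phi|^2}{2\varepsilon}\,\nu_1\wedge\nu_2\Big|^2 \tag{1.6}
$$
for strings. Here $D^\top$ is the part of $D$ orthogonal to the $\nu_i$, and all norms are Euclidean. Let $T$ be the energy momentum tensor and $e=T(\partial_t,\partial_t)$ the energy density. With $m=\max(n,2)$, set
$$
M(t)=\int\Big(E+r^{-m-1/4}\min\big(|z-\phi|^2,r^2\big)\,e\Big)\,dx\,dz. \tag{1.7}
$$

The topological charge is the closed $k$-form $\mu=\sqrt{2W(\Phi)}\,d\Phi$ for walls and $\mu=\frac12d\big(\operatorname{Im}(\bar\Phi D\Phi)+A\big)$ for strings. The tension is $\sigma=\int_{-1}^1\sqrt{2W}$ and $\sigma=\pi$ respectively. The position of the defect is its center of charge
$$
\zeta(t,x)=\sigma^{-1}\int z\,\mu(\partial_{z_1},\dots,\partial_{z_k})\,dz,
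$$
taken as a principal value at infinity. Finally, $\gamma\,dt\,dx$ is the area element of $\Sigma$ and $\Pi$ is the tangential part of the Minkowski metric. So $-\sigma\gamma\Pi$ is the energy momentum tensor of a Nambu–Goto membrane.

**Theorem.** *There is a constant $C$, depending only on $\phi$, such that every smooth solution of (1.1) or (1.2) on a time interval $[0,T_*)$, $T_*\le\infty$, satisfies*
$$
M(t)\le C\,M(0),\qquad 0\le t<T_*. \tag{1.8}
$$
*For each $0<\varepsilon\le1$ there are smooth initial data with $M(0)\le C'\varepsilon^2$. The corresponding solutions satisfy, for almost every $t<T_*$,*
$$
\int_{\mathbf R^n}\min(\mathcal R,\mathcal R^2)\,dx\le C'\varepsilon^2,\qquad
\mathcal R=|\partial(\zeta-\phi)|+\Big|\int T\,dz+\sigma\gamma\Pi\Big|. \tag{1.9}
$$
*The constant $C'$ depends only on $\phi$ and $W$.*

In the physical dimensions $T_*=\infty$. For (1.1) with $W=(1-\Phi^2)^2/2$ and $n\le2$ this follows from Jörgens [Jö], and for (1.2) from Eardley and Moncrief [EM], in both cases together with finite speed of propagation. The slope, velocity and energy momentum of the defect then agree with those of $\Sigma$ up to $O(\varepsilon)$, in the sense of (1.9), for all time. This is a bound at the level of the energy of $\phi$, which is conserved, so it remains meaningful after $\phi$ has decayed pointwise.

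That defects should sweep out minimal surfaces was argued by Nielsen and Olesen [NO] for strings and by Neu [N1] for walls. Jerrard [J1] proved it for walls, and Czubak and Jerrard [CJ] proved it for the abelian Higgs model in a range of couplings. Del Pino, Jerrard and Musso [PJM] gave a precise description of the wall, and Bellettini, Novaga and Orlandi [BNO] identified the limit under additional hypotheses. The convergence theorems hold on a compact time interval, with constants that depend on it. For infinite times there are the exact travelling waves of [VV]. There is also Cuccagna's theorem [Cu] on the stability of the flat wall in $\mathbf R^{1+3}$, in which $\varepsilon$ is fixed and the perturbation is small on the scale of the wall. To our knowledge the theorem above is the first derivation of the minimal surface equation from a field theory that is uniform in time. It does not cover closed defects, singular surfaces, or couplings other than the self-dual one.

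The proof compares the energy momentum with the topological charge, as in Bogomolny's bound [B1]. Relative energies built on calibrations have been used for other flows by Jerrard and Smets [JS] and by Fischer, Laux and Simon [FLS]. A weight involving the squared distance to the surface appears in [J1].

A direct energy estimate loses a factor $\exp(C\int\|\partial^2\phi\|_{L^\infty}dt)$, and this integral diverges for $n\le3$. We avoid the loss in two steps. First, we do not use normal coordinates near $\Sigma$. The vertical translates of $\Sigma$ foliate all of space time by minimal surfaces, and this gives a causal current with density comparable to $E$ everywhere. Second, the divergence of that current satisfies a null condition. The terms that are linear in the curvature are bounded by the flux through light cones, and are absorbed by Alinhac's ghost weight [A1]. The remaining terms have null forms in $\phi$ as coefficients, and the two dangerous ones are removed by a virial correction. No spectral information about the kink or the vortex is used.

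## 2. The identity using translates of the surface

We write $Y\cdot Z$ for the Minkowski product, of signature $(-,+,\dots,+)$, and use it to identify vectors with covectors. The flat connection is $\nabla$. In this section and the next, constants depend only on $\phi$ unless otherwise stated.

Put $y=z-\phi(t,x)$. The level sets of $y$ are translates of $\Sigma$, so they are minimal. Let $\tau$ be their tangent plane and $Y^\top$ the projection of $Y$ on $\tau$. We obtain $\nu_1,\dots,\nu_k$ from $\nabla y^1,\dots,\nabla y^k$ by the Gram–Schmidt process. Then
$$
\det(\nu_i\cdot\partial_{z_j})=\det(\nabla y^i\cdot\nabla y^j)^{-1/2}=\gamma^{-1}.
$$
Let $X=\partial_t^\top$. It is future directed and $X\cdot X\le-1$.

All these objects are smooth functions of $\partial\phi$, and $\partial\phi$ stays in a compact set on which the graph is timelike. For $n\ge2$ this is (1.4), and for $n=1$ it is checked at the start of Section 3. We also fix an orthonormal frame $e_\alpha$ of $\tau$ that is a smooth function of $\partial\phi$, with dual frame $e^\alpha$.

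We use only the following properties of the field, which are verified in Sections 4 and 5. The tensor $T$ is symmetric, continuous and divergence free, and $\mu$ is a continuous closed $k$-form. Let $\mu_N=\mu(\nu_1,\dots,\nu_k)$, and let $\mu_i(Y)$ be the same expression with $\nu_i$ replaced by $Y$. For $Y\in\tau$ and any $Z$ define
$$
S(Y,Z)=T(Y,Z)+\mu_N\,Y\cdot Z-\sum_i\mu_i(Y)\,\nu_i\cdot Z. \tag{2.1}
$$
This form is symmetric when both arguments lie in $\tau$. The properties are
$$
T(Y,Z)\ge0\ \text{ for future causal }Y,Z,\qquad |\mu|\le Ce, \tag{2.2}
$$
$$
S(Y,Z)\ge0\ \text{ for future causal }Y\in\tau\text{ and }Z,\qquad C^{-1}E\le S(X,\partial_t)\le CE, \tag{2.3}
$$
$$
|T(\nu_i,\cdot)|\le C\sqrt{eE},\qquad |\mu(Y,\dots)|\le C|Y|\sqrt{eE}\quad\text{for }Y\in\tau, \tag{2.4}
$$
and, if $n\ge2$,
$$
T(\nu,Y)^2\le C|Y|\,e\,S(X,Y)\quad\text{for future causal }Y\in\tau. \tag{2.5}
$$

The vectors $C|Z|X\pm Z$ are future causal when $C$ is large. Hence $|T|\le Ce$, $T(X,X)\ge ce$, $E\le Ce$, and for $Y\in\tau$
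$$
|S(Y,Z)|\le C|Y||Z|E,\qquad |S(Y,Z)|\le C|Z|\,S(X,Y)\ \text{ if }Y\text{ is future causal}. \tag{2.6}
$$
Let $\mu_0=\mu(\partial_{z_1},\dots,\partial_{z_k})$. From (2.1), (2.4) and (2.6) we get
$$
T=-\mu_N\Pi+O(\sqrt{eE}),\qquad \mu_0=\gamma^{-1}\mu_N+O(\sqrt{eE}),\qquad \mu_0\ge ce-CE. \tag{2.7}
$$
The last inequality follows from the first two relations by evaluating $T(X,X)$.

For vector fields $Y_0,\dots,Y_k$ let
$$
K[Y_0,\dots,Y_k]=\sum_i(-1)^i\mu(Y_0,\dots,\widehat{Y_i},\dots,Y_k)\,Y_i .
$$
The invariant formula for $d\mu=0$ gives
$$
\operatorname{div}K=\sum_i(-1)^i(\operatorname{div}Y_i)\,\mu(\dots\widehat{Y_i}\dots)-\sum_{i<j}(-1)^{i+j}\mu([Y_i,Y_j],\dots\widehat{Y_i}\dots\widehat{Y_j}\dots). \tag{2.8}
$$
Our basic current is
$$
J=-T(X,\cdot)-K[X,\nu_1,\dots,\nu_k],\qquad\text{so that}\qquad -J\cdot Z=S(X,Z). \tag{2.9}
$$
By (2.3) it is future causal and its time component is comparable to $E$.

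We now compute its divergence. Set
$$
h_{ij}=\nu_j\cdot\nabla_{\nu_i}X,\qquad U_i=[X,\nu_i]^\top,\qquad V=[\nu_1,\nu_2]^\top .
$$
All terms containing $V$ are to be omitted if $k=1$. Repeated indices are summed.

The symmetry of the second fundamental form gives $\nu_i\cdot\nabla_{e_\alpha}X=-e_\alpha\cdot\nabla_X\nu_i$. Since $T$ is divergence free, it follows that
$$
\operatorname{div}T(X,\cdot)=T\big((\nabla_{e_\alpha}X)^\top,e^\alpha\big)-T(U_i,\nu_i)+h_{ij}T(\nu_i,\nu_j).
$$
Next, (2.8) gives
$$
\operatorname{div}K[X,\nu_1,\dots,\nu_k]=\mu_N\operatorname{div}X+\mu_i([X,\nu_i])-\mu_i(X)\operatorname{div}\nu_i+\mu([\nu_1,\nu_2],X).
$$
Here $\operatorname{div}X=e^\alpha\cdot\nabla_{e_\alpha}X+h_{ii}$ and $\mu_i([X,\nu_i])=\mu_i(U_i)-h_{ii}\mu_N$.

The level sets are minimal, so the trace of $\nabla\nu_i$ over $\tau$ vanishes. If $k=1$ this says that $\operatorname{div}\nu=0$. If $k=2$ it says that the normal part of $[\nu_1,\nu_2]$ is $(\operatorname{div}\nu_2)\nu_1-(\operatorname{div}\nu_1)\nu_2$, and its contribution cancels $-\mu_i(X)\operatorname{div}\nu_i$. Adding up, we obtain
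$$
\operatorname{div}J=-S\big((\nabla_{e_\alpha}X)^\top,e^\alpha\big)+S(U_i,\nu_i)-h_{ij}T(\nu_i,\nu_j)-\mu(V,X). \tag{2.10}
$$
The first two terms are of size $E$, with coefficients as large as the curvature of $\Sigma$. The last two are only of size $\sqrt{eE}$, but their coefficients decay much faster.

## 3. The estimate using vector fields

Let
$$
u=t-|x|,\qquad \langle u\rangle=1+|u|,\qquad L=\partial_t+\frac{x}{|x|}\cdot\partial_x,\qquad \bar\partial_l=\partial_{x_l}+\frac{x_l}{|x|}\partial_t .
$$
Then $\nabla u=-L$, and for a function $f(t,x)$ we have
$$
\nabla f=-(\partial_tf)L+O(|\bar\partial f|),\qquad \langle u\rangle|\partial f|+r|\bar\partial f|\le C|\Gamma f|, \tag{3.1}
$$
see [K1]. Let $G$ stand for any smooth function of $\partial\phi$, and $h$ for any finite sum of terms $G_1\nabla_{\nu_i}G_2$. The coefficients $h_{ij}$ and the components of $V$ and of $\nabla_{\nu_i}X$ are of this second type. We claim that
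$$
|\partial G|\le C\langle u\rangle^{-3/2},\qquad |\bar\partial G|+|\bar\partial\phi|\le Cr^{-3/2}, \tag{3.2}
$$
$$
|h|+\langle u\rangle|\partial h|+r|\bar\partial h|+r^{1/2}|h||\partial G|\le Cr^{-m}. \tag{3.3}
$$

Suppose first that $n\ge2$. By (1.4) and (3.1), $|\partial G|\le Cr^{-1/2}\langle u\rangle^{-1}$, and (3.2) follows. Since $\nabla y\cdot\nabla G=-Q(\phi,G)$, where $Q(f,g)=\partial^\alpha f\,\partial_\alpha g$, the function $h$ is a sum of terms $G\,Q(\phi,\partial\phi)$. The null form satisfies
$$
|Q(f,g)|\le Cr^{-1}|\Gamma f||\Gamma g|,\qquad \Gamma Q(f,g)=Q(\Gamma f,g)+Q(f,\Gamma g)+c\,Q(f,g).
$$
Hence $|h|+|\Gamma h|\le Cr^{-n}$, and (3.3) follows from (3.1).

If $n=1$, we use the classical parametrization of the string,
$$
(t,s)\mapsto\Big(t,\ \tfrac12\big(a(s+t)+b(s-t)\big)\Big).
$$
Here $a'$ and $b'$ are unit vectors, both equal to $\partial_x$ outside a compact set. So for large $t$ the vector $\partial_t+\partial_x$ is tangent to $\Sigma$ where $s\ge0$, and $\partial_t-\partial_x$ is tangent where $s\le0$. Also $x=s+O(1)$. Therefore, after some time $t_0$, on each side of $x=0$ the function $\phi$ depends only on $u$, and $\partial\phi$ has compact support in $u$. In that region $\bar\partial\phi=0$, $h=0$ and $\gamma=1$. Before time $t_0$ the derivatives of $\phi$ have compact support. This proves (3.2) and (3.3), as well as the compactness used in Section 2. Note that if $n=1$ then $h$ vanishes outside a bounded set of $(t,x)$.

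We begin with the first two terms in (2.10). Let $E_L=S(X,L)$ be the flux of $J$ through the cones $u=\text{const}$, so that $0\le E_L\le CE$. The vector $L^\top$ is future causal. Since $L\cdot\nabla y=-L\phi$, we have
$$
|L-L^\top|\le Cr^{-3/2},\qquad S(X,L^\top)\le E_L+Cr^{-3/2}E. \tag{3.4}
$$
By (3.1) and (3.2), $\nabla_{e_\alpha}X=-(L\cdot e_\alpha)\partial_tX+O(r^{-3/2})$, and likewise for $\nu_i$. Using the symmetry of $S$ on $\tau$ and of the second fundamental form, we find
$$
S\big((\nabla_{e_\alpha}X)^\top,e^\alpha\big)=-S\big(L^\top,(\partial_tX)^\top\big)+O(r^{-3/2}E),
$$
$$
U_i=(X\cdot\nabla_{e_\alpha}\nu_i)e^\alpha-(\nabla_{\nu_i}X)^\top=-(X\cdot\partial_t\nu_i)L^\top+O(r^{-3/2}).
$$
By (2.6), (3.2) and (3.4), the first two terms in (2.10) are bounded by $C_1\langle u\rangle^{-3/2}E_L+Cr^{-3/2}E$.

Introduce the ghost weight
$$
\Omega=\exp\Big(-(C_1+1)\int_{-\infty}^u\langle v\rangle^{-3/2}dv\Big),\qquad c\le\Omega\le1 .
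$$
Since $J\cdot\nabla u=E_L$, we obtain
$$
\operatorname{div}(\Omega J)\le-\Omega\langle u\rangle^{-3/2}E_L+Cr^{-3/2}E-\Omega\big(h_{ij}T(\nu_i,\nu_j)+\mu(V,X)\big). \tag{3.5}
$$

Next we remove the last term of (3.5). Let $s_i=\nu_i\cdot(y^j\partial_{z_j})$. The covector $(\nu_i\cdot\partial_{z_j})\nabla y^j$ vanishes on $\tau$. It agrees with $\nu_i$ on any vector $Z$, because $Z-(Z\cdot\nabla y^j)\partial_{z_j}\in\tau$. Hence
$$
\nabla s_i=\nu_i+y^j\,\nabla(\nu_i\cdot\partial_{z_j}). \tag{3.6}
$$
For a number $0<\ell\le1$, to be chosen below, put
$$
\rho=\frac{|y|}{\ell r},\qquad \beta=\frac{\rho^2}{1+\rho^2},\qquad \lambda=r^{7/4-m}\beta,\qquad \tilde s_i=(1-\beta)s_i .
$$
Then $\lambda\le r^{-1/4}$, and for fixed $\ell$ the function $\lambda$ is comparable to the weight in (1.7). By (3.6),
$$
|\tilde s_i|\le C\ell r\sqrt\beta,\qquad |\nabla\tilde s_i-\nu_i|\le C(1+r|\partial G|)\sqrt\beta. \tag{3.7}
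$$
The correction is the current
$$
I=h_{ij}\,\tilde s_i\,T(\nu_j,\cdot)+\tilde s_1K[\nu_1,V,X].
$$
Every component of $K[\nu_1,V,X]$ contains $\mu$ evaluated on a tangent vector. So (2.4), (3.3) and (3.7) give
$$
|I|\le C\ell\, r^{1-m}\sqrt{\beta eE}\le C\ell\sqrt{\lambda eE}, \tag{3.8}
$$
with $C$ independent of $\ell$. We claim that
$$
\operatorname{div}(\Omega I)=\Omega\big(h_{ij}T(\nu_i,\nu_j)+\mu(V,X)\big)+O\Big(r^{1/2-m}\sqrt{\beta eE}+r^{1-m}\langle u\rangle^{-1}\sqrt{\beta eE_L}\Big). \tag{3.9}
$$

The divergence of the first part of $\Omega I$ is
$$
\Omega h_{ij}\,T(\nu_j,\nabla\tilde s_i)+\Omega h_{ij}\tilde s_i\operatorname{div}T(\nu_j,\cdot)+\tilde s_i\,T\big(\nu_j,\nabla(\Omega h_{ij})\big).
$$
We treat the three terms in turn.

By (2.4), (3.3) and (3.7), the first term is $\Omega h_{ij}T(\nu_i,\nu_j)+O(r^{1/2-m}\sqrt{\beta eE})$.

In the second term, $\operatorname{div}T(\nu_j,\cdot)$ is the contraction of $T$ with $\nabla\nu_j$. We use the first relation in (2.7). The contraction of $\Pi$ with $\nabla\nu_j$ vanishes by minimality, so $|\operatorname{div}T(\nu_j,\cdot)|\le C|\partial G|\sqrt{eE}$. The second term is therefore $O(r^{1/2-m}\sqrt{\beta eE})$.

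If $n=1$, the third term is $O(\sqrt{\beta eE})$ and is supported in a bounded set of $(t,x)$, which is enough. If $n\ge2$, then
$$
\nabla(\Omega h)=-\partial_t(\Omega h)L+O(r^{-m-1}),\qquad |\partial_t(\Omega h)|\le Cr^{-m}\langle u\rangle^{-1}.
$$
By (2.4), (2.5) and (3.4), $|T(\nu,L)|\le C\sqrt{eE_L}+Cr^{-3/4}\sqrt{eE}$. So the third term is also an error of the kind allowed in (3.9).

The second part of $I$ is present only when $n=1$, and it is then supported in a bounded set of $(t,x)$. By (3.7),
$$
\nabla\tilde s_1\cdot K[\nu_1,V,X]=\mu(V,X)+O(\sqrt{\beta eE}).
$$
The bracket $[V,X]$ lies in $\tau$. Hence every term of (2.8) for $K[\nu_1,V,X]$ contains $\mu$ evaluated on a tangent vector, and is $O(\sqrt{eE})$ by (2.4). This proves (3.9).

Since $\beta=r^{m-7/4}\lambda$, for every $\eta>0$ the error in (3.9) is at most
$$
\eta\,\frac{\lambda e}{r}+C_\eta\Big(r^{1/4-m}E+r^{5/4-m}\langle u\rangle^{-2}E_L\Big).
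$$
Recall that $m\ge2$. For $r$ large, depending on $\eta$, the last term is absorbed by the negative term in (3.5). For bounded $r$ it is at most $C_\eta r^{-5/4}E$. Thus
$$
\operatorname{div}\big(\Omega(J+I)\big)\le\eta\,\frac{\lambda e}{r}+C_\eta r^{-5/4}E. \tag{3.10}
$$

It remains to control $\lambda e$. For this we use the current $K_0=K[\partial_t,\partial_{z_1},\dots,\partial_{z_k}]$. It is divergence free, its time component is $\mu_0$, and $|K_0|\le Ce$. Regard $\lambda$ as a function of $(t,x,y)$. Then
$$
\operatorname{div}(\lambda K_0)=\mu_0\,\partial_t\lambda-\sum_i\partial_{y^i}\lambda\;\mu(\partial_{z_1},\dots,\partial_t+\phi_t\cdot\partial_z,\dots,\partial_{z_k}),
$$
with $\partial_t+\phi_t\cdot\partial_z$ in the $i$th place. This vector lies in $\tau$, and no derivative of $\partial\phi$ appears. Moreover
$$
\frac{\lambda}{4r}\le-\partial_t\lambda\le\frac{C\lambda}{r},\qquad |\partial_y\lambda|\le C\ell^{-1}r^{-9/8}\sqrt\lambda .
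$$
By (2.4), (2.7) and the Cauchy–Schwarz inequality,
$$
\operatorname{div}(\lambda K_0)\le-c\,\frac{\lambda e}{r}+C_\ell\, r^{-5/4}E. \tag{3.11}
$$

We now put
$$
\mathbf J=\Omega(J+I)+\delta\lambda K_0 .
$$
By (2.3), (2.7) and (3.8), its time component satisfies
$$
\mathbf J^0\ge cE-C\ell\sqrt{\lambda eE}+\delta(c\lambda e-CE),
$$
with constants independent of $\delta$ and $\ell$. We fix first $\delta$ and then $\ell$ so small that $\mathbf J^0\ge c(E+\lambda e)$. We then take $\eta$ so small that (3.11) absorbs the first term on the right of (3.10). This gives
$$
c(E+\lambda e)\le\mathbf J^0\le|\mathbf J|\le C(E+\lambda e),\qquad \operatorname{div}\mathbf J\le C(1+t)^{-5/4}\,\mathbf J^0 .
$$
All multipliers are locally Lipschitz, so the divergence theorem applies. Integrate over the truncated cone $\{|(x,z)|\le R-C_2t\}$, where $C_2$ is so large that $|\mathbf J|\le C_2\mathbf J^0$. The flux through the side then has the favorable sign. Since $(1+t)^{-5/4}$ is integrable, Grönwall's lemma gives a bound independent of $t$ and $R$. Letting $R\to\infty$ proves (1.8).

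Finally we derive (1.9), allowing the constants to depend also on $\sigma$. We assume that $M(0)\le C\varepsilon^2$, and that at $t=0$ the function $\mu_0$ decays exponentially in $z$ and has integral $\sigma$ over each fiber. By (1.8), $\int e\,dz$ is locally integrable in $(t,x)$. Since $\mu$ is closed, for a test function $\chi(z)$ and any of the derivatives $\partial_\alpha$ in $(t,x)$ we have
$$
\partial_\alpha\int\chi\,\mu_0\,dz=-\sum_i\int\partial_{z_i}\chi\;\mu(\partial_{z_1},\dots,\partial_\alpha,\dots,\partial_{z_k})\,dz .
$$
Taking for $\chi$ a cutoff at scale $R$ and letting $R\to\infty$ shows that $\int\mu_0\,dz=\sigma$ almost everywhere. Taking $z_i$ times the cutoff shows that the principal value defining $\zeta$ exists as a distribution, and that
$$
\sigma\,\partial_\alpha(\zeta-\phi)^i=-\int\mu(\partial_{z_1},\dots,\partial_\alpha+\partial_\alpha\phi\cdot\partial_z,\dots,\partial_{z_k})\,dz .
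$$
The vector in the $i$th place lies in $\tau$. Let $f=\int E\,dz$. By (2.7), $\int e\,dz\le C(1+f)$. Hence (2.4) and (2.7) give
$$
\mathcal R\le C\int\sqrt{eE}\,dz\le C(f^{1/2}+f).
$$
Therefore $\min(\mathcal R,\mathcal R^2)\le Cf$, and (1.9) follows from (1.8).

## 4. The proof for domain walls

We must verify (2.2)–(2.5) and construct the data. Let $p=\sqrt\varepsilon\,d\Phi$ and $w=\sqrt{2W(\Phi)/\varepsilon}$. Then
$$
T(Y,Z)=p(Y)p(Z)-\tfrac12(Y\cdot Z)(p\cdot p+w^2),\qquad e=\tfrac12(|p|^2+w^2),\qquad \mu=wp .
$$
Equation (1.1) makes $T$ divergence free, and (2.2) is standard. The form $\mu$ is closed because it is the differential of $\int^\Phi\sqrt{2W}$.

For a covector $P$, let
$$
T_P(Y,Z)=P(Y)P(Z)-\tfrac12(Y\cdot Z)\,P\cdot P
$$
be the energy momentum tensor of a free massless field. Take $P=p-w\nu$, so that $|P|^2=E$. For $Y\in\tau$ we have $p(Y)=P(Y)$, and therefore
$$
S(Y,Z)=p(Y)\big(p(Z)-w\,\nu\cdot Z\big)-\tfrac12(Y\cdot Z)\big(p\cdot p+w^2-2w\,p(\nu)\big)=T_P(Y,Z). \tag{4.1}
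$$
Thus (2.3) is the dominant energy condition for $T_P$. For $Y\in\tau$ we also have
$$
T(\nu,Y)=p(\nu)P(Y),\qquad \mu(Y)=wP(Y),\qquad T(\nu,\nu)=\tfrac12\big(p(\nu)+w\big)P(\nu)-\tfrac12P^\top\!\cdot P^\top .
$$
This gives (2.4).

For (2.5), choose an orthonormal frame with $e_0$ parallel to $X$ and $Y=Y^0(e_0+ve_1)$, where $0\le v\le1$. Then
$$
T_P(e_0,Y)=Y^0\Big(\tfrac12\sum_aP(e_a)^2+vP(e_0)P(e_1)\Big)\ge\frac{P(Y)^2}{2Y^0},
$$
and (2.5) follows.

Let $\Phi_0$ be the kink, with $\Phi_0'=\sqrt{2W(\Phi_0)}$ and $\Phi_0(0)=0$. Its derivative decays exponentially. As initial data we take the value and the time derivative of $\Phi_0(s_1/\varepsilon)$ at $t=0$, where $s_1=y/\gamma$. By (3.6), at $t=0$,
$$
E=\varepsilon^{-1}\Phi_0'(s_1/\varepsilon)^2\,y^2\,|\nabla\gamma^{-1}|^2,\qquad e\le C\varepsilon^{-1}\Phi_0'(s_1/\varepsilon)^2(1+y^2).
$$
Since $\gamma^2=1+Q(\phi,\phi)$, the null form estimate gives $|\nabla\gamma^{-1}|\le Cr^{-m}$. Integrating first in $z$, we get
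$$
M(0)\le C\varepsilon^2\int_{\mathbf R^n}\big(r^{-2m}+r^{-m-1/4}\big)\,dx\le C\varepsilon^2 .
$$
At $t=0$ the function $\mu_0=\sqrt{2W(\Phi)}\,\partial_z\Phi$ decays exponentially in $z$ and has integral $\sigma$. The theorem is proved for (1.1).

## 5. The proof for vortex strings

Let $p=D\Phi$, $f=\varepsilon F$ and $w=(1-|\Phi|^2)/(2\varepsilon)$. Then
$$
T(Y,Z)=\operatorname{Re}\big(\overline{p(Y)}\,p(Z)\big)+f(Y,\cdot)\cdot f(Z,\cdot)-\tfrac12(Y\cdot Z)\big(\bar p\cdot p+\tfrac12f_{ab}f^{ab}+w^2\big),
$$
$$
\mu(Y,Z)=\operatorname{Im}\big(\overline{p(Y)}\,p(Z)\big)+w\,f(Y,Z).
$$
Again $T$ is divergence free, $\mu$ is closed, and (2.2) is standard. Put
$$
q=p^\top,\qquad \kappa=p(\nu_1)+i\,p(\nu_2),\qquad H=f-w\,\nu_1\wedge\nu_2,
$$
so that $E=|q|^2+|\kappa|^2+|H|^2$. We split $S$ into the part that is quadratic in $p$ and the part that is quadratic in $(f,w)$.

Fix a point and $Y\in\tau$. The first part is unchanged if $p$ is multiplied by a complex number of modulus one, so we may assume that $q(Y)$ is real. We use the identity
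$$
|p(\nu_1)|^2+|p(\nu_2)|^2-2\operatorname{Im}\big(\overline{p(\nu_1)}\,p(\nu_2)\big)=|\kappa|^2 .
$$
For $Z\in\tau$ the first part of $S(Y,Z)$ is then
$$
q(Y)\operatorname{Re}q(Z)-\tfrac12(Y\cdot Z)(\bar q\cdot q+|\kappa|^2).
$$
For $Z=\nu_1$ it is $q(Y)\operatorname{Re}\kappa$, and for $Z=\nu_2$ it is $q(Y)\operatorname{Im}\kappa$. So for all $Z$ it equals $T_P(Y,Z)+T_{P'}(Y,Z)$, where
$$
P=\operatorname{Re}q+(\operatorname{Re}\kappa)\nu_1+(\operatorname{Im}\kappa)\nu_2,\qquad P'=\operatorname{Im}q .
$$

For the second part, we have $f(Y,\cdot)=H(Y,\cdot)$ since $Y\in\tau$. Also
$$
f(Y,\cdot)\cdot f(Z,\cdot)=H(Y,\cdot)\cdot H(Z,\cdot)+(\nu_1\cdot Z)\,wf(Y,\nu_2)+(\nu_2\cdot Z)\,wf(\nu_1,Y),
$$
$$
\tfrac14f_{ab}f^{ab}+\tfrac12w^2-wf(\nu_1,\nu_2)=\tfrac14H_{ab}H^{ab}.
$$
So the second part is the Maxwell energy momentum tensor $T_H(Y,Z)$ of the two-form $H$. Altogether
$$
S(Y,Z)=T_P(Y,Z)+T_{P'}(Y,Z)+T_H(Y,Z), \tag{5.1}
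$$
and (2.3) follows from the dominant energy condition for the three terms.

The quantities in (2.4) are quadratic forms in $(p,f,w)$. They vanish on the subspace $q=\kappa=H=0$, on which $p(\nu_2)=ip(\nu_1)$ and $f=w\,\nu_1\wedge\nu_2$. Hence they are $O(\sqrt{eE})$, which is (2.4). Condition (2.5) is not needed, since $n=1$.

For the data, let $(\Phi_0,A_0)$ be the vortex of degree one on $\mathbf R^2$, with magnetic field $B$. It solves
$$
(D_1+iD_2)\Phi_0=0,\qquad \varepsilon^2B=\tfrac12(1-|\Phi_0|^2).
$$
It is a rescaling of the solution for $\varepsilon=1$, and by [JT]
$$
\varepsilon|D\Phi_0|+\varepsilon^2|B|+\varepsilon^3|\nabla B|\le Ce^{-c|s|/\varepsilon},\qquad s\in\mathbf R^2 .
$$
Pull it back to $\mathbf R^{1+3}$ by the map $s=(s_1,s_2)$. By (3.6), at $t=0$ we have $\nabla s_i=\nu_i+O(|y|)$, with no error outside a compact set of $x$. Hence $E\le Ce^{-c|y|/\varepsilon}$ on that set and $E=0$ off it. Also $e\le C\varepsilon^{-2}e^{-c|y|/\varepsilon}$. It follows that $M(0)\le C\varepsilon^2$.

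These data must be corrected to satisfy Gauss' law, which is the time component of the second equation in (1.2). Let
$$
\varrho=\varepsilon^2\partial^bF_{0b}-\operatorname{Im}(\bar\Phi D_0\Phi)
$$
be the error at $t=0$. We have $F=B(s)\,ds_1\wedge ds_2$, and the vortex equations imply
$$
\varepsilon^2\partial_2B=\operatorname{Im}(\bar\Phi_0D_1\Phi_0),\qquad \varepsilon^2\partial_1B=-\operatorname{Im}(\bar\Phi_0D_2\Phi_0).
$$
So the leading terms in $\varrho$ cancel. What remains is $\varepsilon^2\nabla B$ multiplied by $\nabla s_i\cdot\nabla s_j-\delta_{ij}$ and $\nabla s$, and $\varepsilon^2B$ multiplied by first and second derivatives of $s$. Therefore $|\varrho|\le Ce^{-c|y|/\varepsilon}$, and $\varrho$ has compact support in $x$. In particular $\|\varrho\|_{L^2}\le C\varepsilon$.

On each plane $x=\text{const}$ we have $|\Phi|\ge1/2$ outside a disc of radius $C\varepsilon$. Poincaré's inequality then gives
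$$
\|\theta\|_{L^2}^2\le C\big(\varepsilon^2\|\nabla\theta\|_{L^2}^2+\|\Phi\theta\|_{L^2}^2\big).
$$
So the equation $(-\varepsilon^2\Delta+|\Phi|^2)\theta=\varrho$ has a smooth solution in $H^1(\mathbf R^3)$, and
$$
\varepsilon^2\|\nabla\theta\|_{L^2}^2+\|\Phi\theta\|_{L^2}^2\le C\varepsilon^2 .
$$
We add $i\theta\Phi$ to $D_0\Phi$ and $\partial_j\theta$ to $F_{0j}$. The new data satisfy Gauss' law, and still $M(0)\le C\varepsilon^2$.

The function $\mu_0$ is unchanged by this correction. It decays exponentially in $z$, and its integral over each fiber is $\pi$, since $z\mapsto s$ is an orientation preserving affine map. The results of Section 3 therefore apply, and the theorem is proved for (1.2) as well.
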